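\documentclass[twoside]{amsart}

\usepackage{amsfonts,amssymb}

\title[Finite triangulated categories without models]{Deformed preprojective
algebras of type $L$: higher octahedra and finite triangulated categories
without models}
\author{Claude}
\date{Autonomous unpublished manuscript}


\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\ol}{\overline}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

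\begin{abstract}
Amiot showed that the projective modules over a deformed preprojective algebra
form a triangulated category with finitely many indecomposable objects. Muro
constructed dg enhancements for these categories and asked whether a finite
triangulated category over a perfect field can fail to have one.
We show that it can. For every deformed preprojective algebra of type $L_n$,
$n\ge 2$, over any perfect field, we construct triangulations on the projective
modules which satisfy the octahedral axiom and are neither algebraic nor
topological. The smallest example has two indecomposable objects.
We also determine which finite triangulated categories over a perfect field
have an enhancement: they are exactly those which satisfy one explicit higher
octahedral axiom.
\end{abstract}

\maketitle

\section{Introduction}

Verdier's axioms describe the structure carried by a stable homotopy category.
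We say that a triangulated category \emph{has a model} if it is triangle
equivalent to the homotopy category of a stable $\infty$-category. This is the
case if it has a dg enhancement over some commutative ring (it is
\emph{algebraic}), and also if it is a full triangulated subcategory of the
homotopy category of a stable model category (it is \emph{topological}).

Let $K$ be a field. An additive $K$-linear category is called \emph{finite} if
it is idempotent complete, has finite dimensional morphism spaces, and has only
finitely many indecomposable objects up to isomorphism. It is then equivalent to
the category $\proj\Lambda$ of finitely generated projective modules over a basic
finite dimensional algebra $\Lambda$, its \emph{Auslander algebra}. If the
category is triangulated, then $\Lambda$ is selfinjective and the third syzygy
permutes the non-projective simple modules \cite{Heller}.
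Bia\l kowski, Erdmann and Skowro\'nski \cite{BES} proved that their deformed
preprojective algebras have this property, and Amiot \cite{Amiot} showed that
the projective modules over these algebras do form triangulated categories.
Hanihara and Muro then obtained the following general result.
\medskip

\noindent
{\bf Theorem.} (\cite[Theorem 1.2]{Hanihara}, \cite[Introduction]{Muro})
{\em Let $\Lambda$ be a basic selfinjective algebra over a perfect field.
The following are equivalent.

(i) The category $\proj\Lambda$ admits a triangulation.

(ii) The third syzygy of the bimodule $\Lambda$ is stably isomorphic to an
invertible bimodule.

(iii) The category $\proj\Lambda$ admits a triangulation with a dg enhancement.

\noindent
The suspensions which occur in (iii) are precisely the functors given by the
inverses of the invertible bimodules in (ii).}
\bigskip

This theorem does not say that a \emph{given} triangulation has an enhancement.
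In the introduction to \cite{Muro}, Muro asks whether there are finite
triangulated categories over a perfect field without one.

The closest earlier results are the following. Muro, Schwede and Strickland
\cite{MSS} found a triangulation without a model on $\proj\mathbb{Z}/4$; this
category is not linear over a field. Rizzardo and Van den Bergh \cite{RV}
constructed a triangulated category without an enhancement over a field of
characteristic $0$; this category is not finite. If the octahedral axiom is
dropped, then more is known. There is a pretriangulated category which is not
triangulated \cite{Chen}, and D\'iaz Cabrera and Muro \cite{DM} have given an
exotic finite pretriangulated category over any algebraically closed field.
We have not compared their example with ours, and we claim no novelty for the
existence of finite \emph{pre}triangulated categories without models. Our concern
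is with categories which satisfy all of Verdier's axioms.

We answer Muro's question by means of the deformed preprojective algebras of
type $L$, whose structure was worked out by Holm and Zimmermann \cite{HZ} and by
Bia\l kowski, Erdmann and Skowro\'nski \cite{BES2}. For $n\ge2$ and $p\in K[X]$
the algebra $L_n^p$ has the quiver
$$
\epsilon\,\circlearrowright\;0\;
\underset{\ol a_0}{\overset{a_0}{\rightleftarrows}}\;1\;
\underset{\ol a_1}{\overset{a_1}{\rightleftarrows}}\;\cdots\;
\underset{\ol a_{n-2}}{\overset{a_{n-2}}{\rightleftarrows}}\;n-1 .
$$
Paths are composed from left to right, and the relations are
\begin{gather*}
\epsilon^2+a_0\ol a_0+\epsilon^3p(\epsilon)=0,\qquad
\epsilon^{2n}=0,\qquad \ol a_{n-2}a_{n-2}=0,\\
\ol a_{i-1}a_{i-1}+a_i\ol a_i=0\qquad(1\le i\le n-2).
\end{gather*}

\begin{Theorem}\label{thm-exotic}
Let $K$ be a perfect field, $n\ge2$ and $p\in K[X]$. For every $c\in K$ the
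category $\proj L_n^p$ carries a structure $\T_c$ of $K$-linear triangulated
category, satisfying the octahedral axiom, with the following properties.
\begin{enumerate}
\item[(a)] The category $\T_c$ has a model if and only if $c=0$.
\item[(b)] If $K$ has characteristic $0$, $p=0$ and $c\ne0$, then no positive
power of the suspension of $\T_c$ is isomorphic to the identity functor.
\item[(c)] If $K$ has characteristic $2$ and $p=1$, then the categories $\T_c$,
$c\in K$, are pairwise inequivalent as $K$-linear triangulated categories.
\end{enumerate}
\end{Theorem}

Thus finite triangulated categories need not have models, need not be periodic,
and can vary in continuous families on a fixed additive category.

It remains to say which finite triangulated categories do have a model.
The octahedral axiom concerns two composable morphisms. Its analogues for longer
chains were suggested by Beilinson, Bernstein and Deligne \cite[1.1.14]{BBD} and
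developed by Maltsiniotis \cite{Maltsiniotis} and K\"unzer \cite{Kuenzer}.
In Definition~\ref{def-ON} we state a weak form $(\mathrm O_N)$ of the axiom for
chains of $N$ objects. It turns out to be the only obstruction.

\begin{Theorem}\label{thm-model}
Let $\T$ be a finite $K$-linear triangulated category over a perfect field $K$,
and let $\ell$ be the Loewy length of its Auslander algebra. The following are
equivalent.
\begin{enumerate}
\item[(a)] $\T$ has a dg enhancement over $K$.
\item[(b)] $\T$ has a model.
\item[(c)] $\T$ satisfies $(\mathrm O_N)$ for all $N\ge2$.
\item[(d)] $\T$ satisfies $(\mathrm O_{2\ell})$.
\end{enumerate}
\end{Theorem}

In particular, a finite topological triangulated category over a perfect field
is algebraic. The two theorems together show that Verdier's axioms do not imply
the higher octahedral axioms: for $c\ne0$ the category $\T_c$ violates
$(\mathrm O_{4n})$.

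The category $\T_c$ is obtained from the enhanced category $\T_0$ by composing
the suspension with the outer automorphism
$\epsilon\mapsto\epsilon+c\,\epsilon^{2n-1}$ of $L_n^p$. We prove that this
automorphism cannot be detected on any short exact sequence of modules, and that
this suffices for the octahedral axiom. Long chains of morphisms, on the other
hand, detect every outer automorphism.

Section~\ref{sec-general} contains the arguments which apply to arbitrary
selfinjective algebras: a method for changing the suspension of a triangulation,
and a uniqueness result for triangulations with higher octahedra.
In Section~\ref{sec-L} we verify the hypothesis of this method for $L_n^p$.
The two theorems are deduced in Section~\ref{sec-main}.

\section{Triangulations on projective modules over selfinjective algebras}
\label{sec-general}

In this section $\Lambda$ is a finite dimensional selfinjective $K$-algebra.
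Modules are finite dimensional left modules, and functors are $K$-linear.
A homomorphism is \emph{stably zero} if it factors through a projective module.
We extend autoequivalences of $\proj\Lambda$ to exact autoequivalences of the
module category.

A \emph{triangulation} on $\proj\Lambda$ is a pair $(\Sigma,\Delta)$, consisting
of an autoequivalence and a class of distinguished triangles, which satisfies
all of Verdier's axioms. We write $(f,g,h)$ for a triangle
$X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{h}\Sigma X$. Since
$\Hom(\Lambda,-)$ is cohomological, distinguished triangles give long exact
sequences of modules.

\subsection{How to change the suspension}

Given the other axioms, the octahedral axiom is equivalent to the following
\emph{mapping cone axiom} of Neeman; see \cite[Theorem 1.8]{Neeman1} and
\cite[Definition 1.3.13 and Proposition 1.4.6]{Neeman2}. Let $(f_1,g_1,h_1)$ and
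$(f_2,g_2,h_2)$ be distinguished, and let $vf_1=f_2u$. Then $(u,v)$ can be
completed to a morphism of triangles $(u,v,w)$ whose mapping cone
\begin{equation}\label{eq-cone}
X_2\oplus Y_1\xrightarrow{\;F\;}Y_2\oplus Z_1\xrightarrow{\;G\;}
Z_2\oplus\Sigma X_1\xrightarrow{\;H\;}\Sigma X_2\oplus\Sigma Y_1
\end{equation}
is distinguished, where
$$
F=\begin{pmatrix}f_2&v\\0&-g_1\end{pmatrix},\qquad
G=\begin{pmatrix}g_2&w\\0&-h_1\end{pmatrix},\qquad
H=\begin{pmatrix}h_2&\Sigma u\\0&-\Sigma f_1\end{pmatrix}.
$$

Let $\sigma$ be an automorphism of $\Lambda$. For a module $M$ let $\Theta M$ be
the same vector space with $a\in\Lambda$ acting as $\sigma(a)$, and put
$\Theta f=f$ for homomorphisms.

\begin{Definition}\label{def-exact}
Let $\zeta:\mathrm{id}\to\Theta$ be an isomorphism of functors on the stable
module category. An isomorphism of modules $M\to\Theta M$ is \emph{admissible}
if it represents $\zeta_M$. We call $\zeta$ \emph{exact} if for every short exact
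sequence of modules there is an isomorphism from this sequence to its image
under $\Theta$ whose three components are admissible.
\end{Definition}

The construction in the next proposition is that of Heller \cite{Heller}, who
described triangulations without the octahedral axiom by natural isomorphisms on
the stable category. The point here is that exactness gives the octahedral axiom
as well. For a related argument, based on a resolution by bimodules, see
\cite[Section 8]{Amiot}.

\begin{Proposition}\label{prop-twist}
Let $(\Sigma,\Delta)$ be a triangulation on $\proj\Lambda$, and suppose that
there is an exact isomorphism $\zeta:\mathrm{id}\to\Theta$. Then $\proj\Lambda$
has a triangulation $(\Sigma',\Delta')$ with $\Sigma'=\Theta\Sigma$.
\end{Proposition}

\begin{proof}
Let $(f,g,h)\in\Delta$ and $M=\im h=\ker\Sigma f$. Then $\Theta M=\ker\Sigma'f$.
For an admissible $\alpha:M\to\Theta M$ we therefore get a homomorphism
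$\alpha h:Z\to\Sigma'X$, and the sequence
\begin{equation}\label{eq-five}
X\xrightarrow{f}Y\xrightarrow{g}Z\xrightarrow{\alpha h}\Sigma'X
\xrightarrow{\Sigma'f}\Sigma'Y
\end{equation}
is exact. Let $\Delta'$ be the class of all triangles $(f,g,\alpha h)$ obtained
in this way.
\smallskip

\noindent{\bf First step: existence and morphisms.}
Every module has an admissible isomorphism, since $\zeta$ is exact. So every
morphism is the first map of a triangle in $\Delta'$. Clearly $\Delta'$ contains
the triangles $(\mathrm{id},0,0)$. By naturality of $\zeta$, admissible
isomorphisms remain admissible when transported along isomorphisms of modules.
Hence $\Delta'$ is closed under isomorphisms.

Let $(f_i,g_i,\alpha_ih_i)\in\Delta'$ for $i=1,2$, put $M_i=\im h_i$, and let
$vf_1=f_2u$. Complete $(u,v)$ to a morphism $(u,v,w)$ between the triangles
$(f_i,g_i,h_i)$. Let $\mu:M_1\to M_2$ be the restriction of $\Sigma u$. The
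homomorphism $\alpha_2^{-1}\mu\alpha_1-\mu$ is stably zero, so it equals
$h_2\kappa$ for some $\kappa:M_1\to Z_2$. Then $w'=w+\kappa h_1$ satisfies
$$w'g_1=g_2v,\qquad \alpha_2h_2w'=\mu\alpha_1h_1=\Sigma'u\,\alpha_1h_1 .$$
This is the axiom on morphisms of triangles. By the five lemma applied to
\eqref{eq-five}, any two triangles in $\Delta'$ with the same first map are
related by an isomorphism of the form $(1,1,w')$. In the remaining steps we may
therefore choose a convenient triangle for each first map.
\smallskip

\noindent{\bf Second step: rotation.}
Let $(f,g,h)\in\Delta$. Apply exactness to the sequence
$0\to\im h\to\Sigma X\to\im\Sigma f\to0$. We obtain admissible isomorphisms
$\alpha,\xi,\gamma$ with $\xi h=\alpha h$ and $\Sigma'f\,\xi=\gamma\,\Sigma f$.
The triangle $(g,h,-\gamma\,\Sigma f)$ belongs to $\Delta'$, and $(1,1,\xi)$ is
an isomorphism from it to $(g,\alpha h,-\Sigma'f)$. So the rotation of
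$(f,g,\alpha h)$ belongs to $\Delta'$.

Conversely, suppose that the rotation of a triangle $(f,g,h')$ belongs to
$\Delta'$. Choose a triangle in $\Delta'$ with first map $f$. The threefold
rotations of these two triangles belong to $\Delta'$ and have the same first map,
so they are isomorphic. As $\Sigma'$ is an equivalence, the two triangles are
isomorphic too. Hence $(f,g,h')\in\Delta'$.
\smallskip

\noindent{\bf Third step: mapping cones.}
Let $vf_1=f_2u$. Choose triangles $(f_i,g_i,h_i)\in\Delta$ and a map $w$ for
which \eqref{eq-cone} lies in $\Delta$. Since $\im H=\ker\Sigma F$, inclusion and
projection give a short exact sequence
$$0\to\im h_2\to\im H\to\im\Sigma f_1\to0 .$$
Choose an isomorphism $(\alpha_2,\beta,\gamma)$ from this sequence to its image
under $\Theta$ with admissible components. Put $h_2'=\alpha_2h_2$. Then
$(f_2,g_2,h_2')$ and $(F,G,\beta H)$ belong to $\Delta'$, and
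$$\beta H=\begin{pmatrix}h_2'&u'\\0&-\gamma\,\Sigma f_1\end{pmatrix}$$
for some $u':\Sigma X_1\to\Sigma'X_2$.

The maps $\gamma\,\Sigma f_1$ and $\Sigma'f_1$ are epimorphisms from isomorphic
projective modules onto the same module. So there is an isomorphism
$\xi:\Sigma X_1\to\Sigma'X_1$ with $\Sigma'f_1\,\xi=\gamma\,\Sigma f_1$. Its
restriction to $\im h_1$ is admissible. Indeed, the stable class of this
restriction depends only on the stable class of $\gamma$, and exactness applied
to $0\to\im h_1\to\Sigma X_1\to\im\Sigma f_1\to0$ shows that it is
$\zeta_{\im h_1}$. Hence $(f_1,g_1,h_1')\in\Delta'$ for $h_1'=\xi h_1$.

From $\Sigma'F\,\beta H=0$ we get
$$\Sigma'f_2\,u'=\Sigma'v\,\gamma\,\Sigma f_1=\Sigma'v\,\Sigma'f_1\,\xi
=\Sigma'f_2\,\Sigma'u\,\xi .$$
As $\ker\Sigma'f_2=\im h_2'$ and $\Sigma X_1$ is projective, there is
$\kappa:\Sigma X_1\to Z_2$ with $u'=\Sigma'u\,\xi+h_2'\kappa$. Put
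$$
\Phi=\begin{pmatrix}1&\kappa\\0&\xi\end{pmatrix},\qquad
G'=\begin{pmatrix}g_2&w-\kappa h_1\\0&-h_1'\end{pmatrix},\qquad
H'=\begin{pmatrix}h_2'&\Sigma'u\\0&-\Sigma'f_1\end{pmatrix}.
$$
Then $\Phi G=G'$ and $H'\Phi=\beta H$. So $(F,G',H')$ is isomorphic to
$(F,G,\beta H)$ and belongs to $\Delta'$. The equations $G'F=0$ and $H'G'=0$ say
that $(u,v,w-\kappa h_1)$ is a morphism from $(f_1,g_1,h_1')$ to
$(f_2,g_2,h_2')$, and $(F,G',H')$ is its mapping cone.
\end{proof}

\subsection{Higher octahedra}

A \emph{chain} of length $N$ is a diagram $X_1\to\dots\to X_N$ in $\proj\Lambda$.
For a projective module $E$ and $1\le a\le b\le N$, the \emph{interval chain}
$E_{[a,b]}$ has $E$ in the positions $a,\dots,b$, joined by identity maps, and $0$
elsewhere. A morphism of chains is \emph{negligible} if it is a sum of morphisms
which factor through interval chains.

Give the set $\{(i,j)\in\mathbb Z^2\mid 0\le i\le j\le i+N+1\}$ the product
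order. An \emph{$N$-pretriangle} is a commutative diagram $F$ in $\proj\Lambda$
indexed by this set, such that $F_{ii}=0=F_{i,i+N+1}$ and the sequence
\begin{equation}\label{eq-face}
F_{ij}\to F_{ik}\to F_{jk}\to F_{j,i+N+1}\to F_{k,i+N+1}
\end{equation}
is exact whenever $0\le i\le j\le k\le i+N+1$. The \emph{base} of $F$ is the
chain $F_{01}\to\dots\to F_{0N}$, and its \emph{end} is the chain
$F_{1,N+1}\to\dots\to F_{N,N+1}$. These notions do not refer to a triangulation.

\begin{Definition}\label{def-ON}
A triangulation $(\Sigma,\Delta)$ on $\proj\Lambda$ satisfies $(\mathrm O_N)$ if
one can assign to each chain $X$ of length $N$ an $N$-pretriangle $F^X$ with base
$X$ and end $\Sigma X$, in such a way that the following hold.
\begin{enumerate}
\item[(i)] For $1\le i<j\le N$ the triangle $X_i\to X_j\to F^X_{ij}\to\Sigma X_i$
is distinguished.
\item[(ii)] Every morphism of chains $\alpha:X\to Y$ extends to a morphism of
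diagrams $F^X\to F^Y$ which is $\Sigma\alpha$ on the ends.
\end{enumerate}
\end{Definition}

These conditions are among the requirements in the higher axioms of
\cite{Maltsiniotis}. The following lemma is well known; compare
\cite{Maltsiniotis} and \cite{GS}.

\begin{Lemma}\label{lem-model}
A triangulation which has a model satisfies $(\mathrm O_N)$ for all $N\ge2$.
\end{Lemma}

\begin{proof}
Chains and morphisms of chains lift from the homotopy category to a stable
$\infty$-category, because a finite totally ordered set is the free category on
a quiver. A lifted chain extends functorially, by successive pushouts, to a
diagram $F$ with $F_{ii}=0=F_{i,i+N+1}$ in which all squares are bicartesian.
Any three consecutive terms of \eqref{eq-face} then form a cofibre sequence.
The square with corners $(0,i)$, $(i,i)$, $(0,N+1)$ and $(i,N+1)$ identifies
$F_{i,N+1}$ with $\Sigma X_i$, naturally in $i$ and in $F$. This gives (ii), and
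(i) is the definition of a distinguished triangle
\cite[Section 1.1.2]{Lurie}.
\end{proof}

The next lemma says that the base of a pretriangle determines its end up to
negligible morphisms. It is essentially contained in \cite[Section 2]{Kuenzer};
we include a proof.

\begin{Lemma}\label{lem-compare}
Let $F$ and $G$ be $N$-pretriangles.
\begin{enumerate}
\item[(a)] Every morphism between their bases extends to a morphism $F\to G$.
\item[(b)] A morphism $F\to G$ which is zero on the bases is negligible on the
ends.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $1\le i<j\le i+N$. The sequences \eqref{eq-face} for the triples
$(i-1,i,j-1)$ and $(i-1,i,j)$ have the same first and the same fourth term. The
usual diagram chase gives the exact Mayer--Vietoris sequence
\begin{equation}\label{eq-MV}
F_{i-1,j-1}\to F_{i-1,j}\oplus F_{i,j-1}\to F_{ij}\to F_{j-1,i+N}.
\end{equation}
We go through these pairs $(i,j)$ in lexicographic order.

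(a) Suppose that the morphism has been defined before $(i,j)$. It gives a map
$F_{i-1,j}\oplus F_{i,j-1}\to G_{ij}$ which vanishes on the image of
$F_{i-1,j-1}$. By \eqref{eq-MV}, and because $G_{ij}$ is injective, this map
factors through $F_{ij}$.

(b) Suppose that $\theta:F\to G$ vanishes before $x=(i,j)$, and put
$x'=(j-1,i+N)$. By \eqref{eq-MV} the map $\theta_x$ factors as
$F_x\to F_{x'}\xrightarrow{\kappa}G_x$. Let $E$ be the diagram which has $G_x$ at
all points $y$ with $x\le y\le x'$, joined by identity maps, and $0$ elsewhere.

If $y\le x'$ and $y\not\ge x$, then $F_y\to F_{x'}$ factors through
$F_{i-1,i+N}=0$ or $F_{j-1,j-1}=0$. So $\kappa$ defines a morphism $F\to E$.
If $y\ge x$ and $y\not\le x'$, then $G_x\to G_y$ factors through $G_{jj}=0$ or
$G_{i,i+N+1}=0$. So the identity of $G_x$ defines a morphism $E\to G$.
The composite $F\to E\to G$ agrees with $\theta$ at $x$ and vanishes before $x$.
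It is negligible on the ends, since $E$ restricts there to an interval chain or
to zero. We subtract it from $\theta$ and continue. After finitely many steps the
remainder vanishes at all $(i,j)$ with $i\le N$.
\end{proof}

\subsection{Higher octahedra determine the triangulation}

We now assume that $\Lambda$ has no simple projective module, and we fix $\ell$
with $\rad^\ell\Lambda=0$. A morphism $P\to Q$ of projective modules is
\emph{radical} if its image lies in $\rad Q$. We call it \emph{small} if its image
lies in $\soc Q$, or equivalently if it vanishes on $\rad P$. The small morphisms
form an ideal of $\proj\Lambda$, consisting of radical morphisms. We write
$\equiv$ for congruence modulo this ideal.

A radical morphism vanishes on the socle, since otherwise it would be a split
monomorphism on some indecomposable summand. Hence it maps $\soc^{i+1}P$ into
$\soc^iQ$. Moreover, the composite of a small and a radical morphism, in either
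order, is zero.

A \emph{left tail} of a projective module $P$ is a chain
$T_{\ell-1}\to\dots\to T_1\to T_0=P$ in which each map $T_{i+1}\to T_i$ has image
$\rad T_i$. Dually, a \emph{right tail} of $P$ is a chain
$P=T^0\to T^1\to\dots\to T^{\ell-1}$ in which each map $T^i\to T^{i+1}$ has kernel
$\soc T^i$. Tails exist, and autoequivalences take tails to tails.

\begin{Lemma}\label{lem-tail}
Let $T$ and $T'$ be left tails of $P$ and $P'$.
\begin{enumerate}
\item[(a)] Every morphism $P\to P'$ is the last component of a morphism $T\to T'$.
\item[(b)] The last component of a negligible morphism $T\to T'$ is small.
\end{enumerate}
The dual statements hold for right tails and first components.
\end{Lemma}

\begin{proof}
Part (a) follows by lifting step by step, as homomorphisms preserve radicals.

For (b), write $t_j:T_j\to P$ and $t_j':T_j'\to P'$ for the composite maps. Their
images are $\rad^jP$ and $\rad^jP'$. It suffices to consider a morphism which
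factors through an interval chain with value $E$ in the positions of
$T_j,\dots,T_0$. Its last component has the form $t_j'uv$ with $v:P\to E$ and
$u:E\to T_j'$. If $j=\ell-1$, then $t_j'$ is small. If $j<\ell-1$, then
$vt_{j+1}=0$. So $v$ vanishes on $\rad^{j+1}P$, and $uv$ has image in
$\soc^{j+1}T_j'$. Since $t_j'$ is a composite of $j$ radical morphisms, $t_j'uv$
has image in $\soc P'$.
\end{proof}

\begin{Proposition}\label{prop-unique}
Let $K$ be perfect, and let $\Lambda$ be a selfinjective algebra without simple
projective modules such that $\rad^\ell\Lambda=0$. Let $(\Sigma,\Delta)$ and
$(\Sigma',\Delta')$ be triangulations on $\proj\Lambda$ which both satisfy
$(\mathrm O_{2\ell})$. Then there is an isomorphism of functors
$\vartheta:\Sigma\to\Sigma'$ such that
$$\Delta'=\{(f,g,\vartheta h)\mid (f,g,h)\in\Delta\}.$$
In other words, the identity functor together with $\vartheta$ is a triangle
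equivalence.
\end{Proposition}

\begin{proof}
For a chain $X$ of length $2\ell$, let $F^X$ and $G^X$ be the pretriangles
provided by the two triangulations. By Lemma~\ref{lem-compare}(a) we may choose a
morphism $F^X\to G^X$ which is the identity on the bases. On the ends it gives a
morphism of chains $\vartheta^X:\Sigma X\to\Sigma'X$. By
Lemma~\ref{lem-compare}, $\vartheta^X$ is invertible modulo negligible morphisms.
By Lemma~\ref{lem-compare}(b) and Definition~\ref{def-ON}(ii),
\begin{equation}\label{eq-natural}
\vartheta^Y\,\Sigma\alpha-\Sigma'\alpha\,\vartheta^X
\quad\text{is negligible for every }\alpha:X\to Y.
\end{equation}

\noindent{\bf First step: components of $\vartheta^X$.}
Fix a left and a right tail for each projective module, taking the zero chain for
the zero module. For $f:P\to Q$ let $X(f)$ be the chain obtained by joining the
left tail of $P$ to the right tail of $Q$ by means of $f$. Let
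$\lambda_f:\Sigma P\to\Sigma'P$ and $\rho_f:\Sigma Q\to\Sigma'Q$ be the two middle
components of $\vartheta^{X(f)}$. Thus
\begin{equation}\label{eq-middle}
\rho_f\,\Sigma f=\Sigma'f\,\lambda_f .
\end{equation}
A negligible morphism restricts to negligible morphisms on both halves of a chain.
So by Lemma~\ref{lem-tail}(b) the maps $\lambda_f$ and $\rho_f$ are invertible
modulo small morphisms, and hence they are invertible.

Put $\lambda_P=\lambda_{P\to0}$ and $\rho_Q=\rho_{0\to Q}$. By
Lemma~\ref{lem-tail}(a), any $g:P\to P'$ extends to a morphism
$X(f)\to X(P'\to0)$. Now \eqref{eq-natural} and Lemma~\ref{lem-tail}(b) give
$\lambda_{P'}\,\Sigma g\equiv\Sigma'g\,\lambda_f$. Taking first $g=1$ and then $g$
arbitrary, we find
\begin{equation}\label{eq-modsmall}
\lambda_f\equiv\lambda_P,\qquad
\lambda_{P'}\,\Sigma g\equiv\Sigma'g\,\lambda_P .
\end{equation}
Dually $\rho_f\equiv\rho_Q$. Equation \eqref{eq-middle} for $f=1$ shows that
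$\rho_P\equiv\lambda_P$. If $f$ is radical, then small morphisms are annihilated by
$\Sigma f$ and $\Sigma'f$, and \eqref{eq-middle} becomes the exact equality
\begin{equation}\label{eq-radical}
\lambda_Q\,\Sigma f=\Sigma'f\,\lambda_P .
\end{equation}

\noindent{\bf Second step: the isomorphism of functors.}
Let $B=\End_\Lambda(\Lambda)$. The small morphisms $\Sigma\Lambda\to\Sigma'\Lambda$
form a bimodule over $B/\rad B$. By \eqref{eq-modsmall} and \eqref{eq-radical},
the map $g\mapsto\lambda_\Lambda\,\Sigma g-\Sigma'g\,\lambda_\Lambda$ is a
$K$-linear derivation from $B/\rad B$ to this bimodule. Since $K$ is perfect,
$B/\rad B$ is separable and the derivation is inner. So we can add a small
morphism to $\lambda_\Lambda$ and obtain an isomorphism $\vartheta_\Lambda$ with
$\vartheta_\Lambda\,\Sigma g=\Sigma'g\,\vartheta_\Lambda$ for all $g\in B$. It
extends uniquely to an isomorphism of functors $\vartheta:\Sigma\to\Sigma'$. As
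every projective module $P$ is a summand of a free module, \eqref{eq-modsmall}
gives $\vartheta_P\equiv\lambda_P$.
\smallskip

\noindent{\bf Third step: the triangles.}
Let $f:P\to Q$. By Definition~\ref{def-ON}(i), the pretriangles $F^{X(f)}$ and
$G^{X(f)}$ contain triangles $(f,g,h)\in\Delta$ and $(f,g',h')\in\Delta'$.
The chosen morphism $F^{X(f)}\to G^{X(f)}$ provides a map $w$ with $wg=g'$ and
$h'w=\lambda_fh$. By \eqref{eq-middle} and the five lemma, $w$ is invertible.
If $f$ vanishes on no non-zero direct summand of $P$, then $h$ is radical. In this
case $\lambda_fh=\vartheta_Ph$, and so $(f,g,\vartheta h)\in\Delta'$.

Every triangle in $\Delta$ is isomorphic to the direct sum of a triangle of this
kind and a triangle $P\to0\to\Sigma P\xrightarrow{1}\Sigma P$. For the latter the
same conclusion is obvious. Thus $\vartheta$ takes $\Delta$ into $\Delta'$. The
image is all of $\Delta'$, because a distinguished triangle is determined up to
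isomorphism by its first map.
\end{proof}

\section{Deformed preprojective algebras of type $L$}
\label{sec-L}

Let $K$ be any field, $n\ge2$, $p\in K[X]$ and $\Lambda=L_n^p$. We write $J$ for
the radical of $\Lambda$ and $\Lambda_0$ for the span of the trivial paths
$e_0,\dots,e_{n-1}$, so that $\Lambda=\Lambda_0\oplus J$. We use the following
results from \cite[Section 3]{HZ}; for the first see also \cite{BES2}.
\begin{enumerate}
\item[(L1)] The algebra $\Lambda$ is symmetric.
\item[(L2)] The algebra $R=e_0\Lambda e_0$ has the basis
$e_0,\epsilon,\dots,\epsilon^{2n-1}$.
\item[(L3)] We have $J^{2n}=0$.
\item[(L4)] The space $R\cap[\Lambda,\Lambda]$ is spanned by the positive powers of
$a_0\ol a_0$.
\end{enumerate}
For (L3), note that the associated graded algebra of $\Lambda$ is a quotient of
$L_n^0$. The latter is graded by path length, and the basis given in \cite{HZ}
consists of paths of length less than $2n$. We fix a symmetrising form
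$\psi:\Lambda\to K$.

\subsection{An automorphism which is trivial on the stable category}

Put $z=\epsilon^{2n-2}$ and $s=\epsilon^{2n-1}$. By (L3), the elements $s$, $za_0$
and $\ol a_0z$ lie in the socle. Since $\Lambda$ is symmetric,
$e_i(\soc\Lambda)e_j=0$ for $i\ne j$. Hence $z$ annihilates all arrows other than
$\epsilon$ on both sides. So $z$ is central, and
\begin{equation}\label{eq-z}
zJ=Ks,\qquad zJ^2=0,\qquad sJ=Js=0,\qquad z\in J^2,\qquad z^2=0 .
\end{equation}
As $Ks$ is a non-zero ideal, $\psi(s)\ne0$.

For $c\in K$ define a linear map $\sigma_c:\Lambda\to\Lambda$ by
$$\sigma_c(a)=a\quad(a\in\Lambda_0),\qquad \sigma_c(a)=a+cza\quad(a\in J).$$
By \eqref{eq-z} this is an automorphism, and $\sigma_c\sigma_{c'}=\sigma_{c+c'}$.
It sends $\epsilon$ to $\epsilon+cs$ and fixes the other arrows. Let $\Theta_c$ be
the corresponding functor on modules.

A \emph{top projection} of a module $M$ is a $\Lambda_0$-linear idempotent map
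$\pi:M\to M$ with kernel $JM$. For such a $\pi$ we put
$$\zeta^\pi:M\to\Theta_cM,\qquad \zeta^\pi(m)=m+cz\,(m-\pi(m)).$$

\begin{Lemma}\label{lem-zeta}
The map $\zeta^\pi$ is an isomorphism of modules. Its stable class $\zeta_M$ does
not depend on $\pi$, and the classes $\zeta_M$ form an isomorphism of functors
$\zeta:\mathrm{id}\to\Theta_c$ on the stable module category.
\end{Lemma}

\begin{proof}
The map is $\Lambda_0$-linear. For $a\in J$, both $\zeta^\pi(am)$ and
$\sigma_c(a)\zeta^\pi(m)$ equal $am+czam$ by \eqref{eq-z}. Moreover $\zeta^\pi-1$
has square zero, so $\zeta^\pi$ is bijective.

Let $f:M\to M'$ be a homomorphism and let $\pi'$ be a top projection of $M'$. Then
$$\zeta^{\pi'}f-f\zeta^\pi=cz\,(f\pi-\pi'f)$$
has image in $zJM'=sM'$, which is also the submodule $s\,\Theta_cM'$ of
$\Theta_cM'$. It remains to observe that for any module $N$ the inclusion of $sN$
in $N$ is stably zero. Indeed, for a projective cover $P\to N$ the epimorphism
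$sP\to sN$ splits, because $sP$ is semisimple.
\end{proof}

\subsection{Endomorphisms with square zero}

Let $W$ be a $\Lambda_0$-module and $P=\Lambda\otimes_{\Lambda_0}W$. If $u$ is a
radical endomorphism of $P$, then there are unique linear maps
$u_\alpha:e_iW\to e_jW$, one for each arrow $\alpha=e_i\alpha e_j$, such that
$$u(1\otimes w)\in\sum_{\alpha=e_i\alpha}\alpha\otimes u_\alpha(w)+J^2P
\qquad\text{for all }w\in e_iW.$$
The next lemma is where the relations of type $L$ enter.

\begin{Lemma}\label{lem-nil}
If $u$ is a radical endomorphism of $P$ with $u^2=0$, then $u_\epsilon^3=0$.
\end{Lemma}

\begin{proof}
Modulo $J^3P$ we have $u^2(1\otimes w)=\sum\alpha\beta\otimes u_\beta u_\alpha(w)$,
summed over the paths $\alpha\beta$ of length two. The only relation in $J^2/J^3$
between such paths starting at $0$ is $a_0\ol a_0=-\epsilon^2$. The coefficients of
$\epsilon^2$ and $\epsilon a_0$ therefore give
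$u_\epsilon^2=u_{\ol a_0}u_{a_0}$ and $u_{a_0}u_\epsilon=0$. Hence
$u_\epsilon^3=u_{\ol a_0}u_{a_0}u_\epsilon=0$.
\end{proof}

Endomorphisms with square zero arise from Auslander--Reiten duality, which we need
in the following explicit form. Let $\Tr:\End(P)\to K$ be the Hattori--Stallings
trace followed by $\psi$. That is, we write an endomorphism as a matrix over
$\Lambda$ and apply $\psi$ to the sum of the diagonal entries. We have
$\Tr(gg')=\Tr(g'g)$. For every module $L$ the pairing
\begin{equation}\label{eq-pairing}
\Hom(L,P)\times\Hom(P,L)\to K,\qquad (a,x)\mapsto\Tr(ax),
\end{equation}
is non-degenerate. For $P=\Lambda$ this is the isomorphism
$\Hom(L,\Lambda)\cong\Hom_K(L,K)$ given by $\psi$, and the general case follows by
additivity.

\begin{Lemma}\label{lem-dual}
Let $b:P\to L$ be a projective cover. Let $\varphi$ be a linear form on $\End(L)$
which vanishes on the stably zero endomorphisms. Then there is $a:L\to P$ such that
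$\varphi(\theta)=\Tr(a\theta b)$ for all $\theta$, and $u=ab$ is a radical
endomorphism of $P$ with $u^2=0$.
\end{Lemma}

\begin{proof}
The map $\theta\mapsto\theta b$ embeds $\End(L)$ in $\Hom(P,L)$, so $a$ exists by
\eqref{eq-pairing}. For all $y:L\to P$ we have
$0=\varphi(by)=\Tr(abyb)=\Tr(y\,bab)$. Thus $bab=0$, and so $ba=0$. It follows
that $u^2=0$ and that $\im u\subseteq\ker b\subseteq JP$.
\end{proof}

\subsection{Short exact sequences}

\begin{Proposition}\label{prop-exact}
The isomorphism $\zeta:\mathrm{id}\to\Theta_c$ is exact.
\end{Proposition}

\begin{proof}
Let $L$ be a submodule of $M$. We have to find an admissible isomorphism
$M\to\Theta_cM$ which preserves $L$ and induces admissible isomorphisms on $L$ and
on $M/L$. Choose $\Lambda_0$-submodules $U\subseteq W$ of $L$ with
$$L\cap JM=U\oplus JL,\qquad L=W\oplus JL .$$
For a $\Lambda_0$-linear map $A:W\to U$, let $\rho_A:L\to L$ be the map which is
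zero on $JL$ and sends $w\in W$ to $zA(w)$. It is a homomorphism of modules, since
$JzU=sU\subseteq sJM=0$.
\smallskip

\noindent{\bf First step.}
We claim that there is a projection $A$ of $W$ onto $U$ for which $\rho_A$ is stably
zero.

Fix one projection $A_0$. The others are the maps $A_0+B$, where $B:W\to U$ is
$\Lambda_0$-linear and vanishes on $U$. Suppose that the claim is false. Then there
is a linear form $\varphi$ on $\End(L)$ which vanishes on the stably zero
endomorphisms and on all these $\rho_B$, but not on $\rho_{A_0}$. Apply
Lemma~\ref{lem-dual} to the projective cover $b:P=\Lambda\otimes_{\Lambda_0}W\to L$.
For any $A:W\to U$ we have $\rho_Ab=b\circ(z\otimes A)$, again because $sU=0$.
The endomorphism $u\circ(z\otimes A)$ of $P$ sends $1\otimes w$ to
$s\otimes u_\epsilon A(w)$ for $w\in e_0W$, and to $0$ for $w\in e_iW$ with $i\ne0$.
Therefore
$$\varphi(\rho_A)=\Tr\bigl(u\circ(z\otimes A)\bigr)
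=\psi(s)\,\tr\bigl(u_\epsilon A\mid e_0W\bigr).$$
The vanishing of all $\varphi(\rho_B)$ now says that $u_\epsilon$ preserves the
subspace $e_0U$. Hence $\varphi(\rho_{A_0})=\psi(s)\,\tr(u_\epsilon\mid e_0U)$.
This is zero because $u_\epsilon$ is nilpotent by Lemma~\ref{lem-nil}, and we have
a contradiction.
\smallskip

\noindent{\bf Second step.}
Take $A$ as in the first step, and let $U'=\ker A$. Then $L=U'\oplus(L\cap JM)$.
So $M$ has a top projection $\pi$ whose image contains $U'$, and $\pi(L)=U'$.
In particular $\pi$ preserves $L$ and induces a top projection on $M/L$. Hence
$\zeta^\pi$ preserves $L$ and induces an admissible isomorphism on $M/L$.

Let $\pi'$ be the top projection of $L$ with image $W$. On $L$ we have
$\pi'-\pi=A\pi'$, and so
$$\zeta^\pi|_L=\zeta^{\pi'}+c\rho_A=\zeta^{\pi'}\circ(1+c\rho_A),$$
where the second equality uses $z^2=0$. The endomorphism $\rho_A$ has square zero
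and is stably zero. Thus $\zeta^\pi|_L$ is admissible as well.
\end{proof}

\section{The main results}
\label{sec-main}

From now on the field $K$ is perfect.

\subsection{Finite triangulated categories with a model}

\begin{proof}[Proof of Theorem~\ref{thm-model}]
The dg nerve of an enhancement is a model, so (a) implies (b). By
Lemma~\ref{lem-model}, (b) implies (c), and (d) is a special case of (c).

Assume (d), and write $\T=\proj\Lambda$. Decompose $\Lambda=\Lambda'\times\Lambda''$,
where $\Lambda''$ is semisimple and $\Lambda'$ has no simple projective module.
The suspension preserves $\proj\Lambda'$ and $\proj\Lambda''$. So $\T$ is the product
of these two triangulated categories, and the first inherits $(\mathrm O_{2\ell})$.

By the theorem of Hanihara and Muro, $\proj\Lambda'$ has some triangulation with a dg
enhancement. It satisfies $(\mathrm O_{2\ell})$ by Lemma~\ref{lem-model}. By
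Proposition~\ref{prop-unique} it is equivalent to the given one.

The algebra $\Lambda''$ is separable, so all its bimodules are stably zero. By the
same theorem, the given suspension on $\proj\Lambda''$ belongs to a triangulation
with a dg enhancement. This is the given triangulation, since the distinguished
triangles in a semisimple category are the direct sums of rotations of trivial
triangles. Hence both factors have dg enhancements, which proves (a).
\end{proof}

\subsection{Finite triangulated categories without a model}

Let $\Lambda=L_n^p$ with $n\ge2$. Over the algebraic closure of $K$, the third syzygy
of the bimodule $\Lambda$ is invertible \cite{BES}; see also \cite[Section 9]{Amiot}.
The same is true over $K$, since syzygies commute with the extension of the perfect
field $K$ and invertibility can be tested after this extension. By the theorem of
Hanihara and Muro, $\proj\Lambda$ therefore has a triangulation with a dg
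enhancement. We denote it by $\T_0$, and its suspension by $\Sigma_0$.

For $c\in K$, Propositions \ref{prop-twist} and \ref{prop-exact} provide a
triangulation $\T_c$ on $\proj\Lambda$ with suspension
$$\Sigma_c=\Theta_c\,\Sigma_0 .$$
For $c=0$ this construction gives back $\T_0$.

To compare these suspensions we attach an automorphism of $R$ to each autoequivalence
$\Phi$ of $\proj\Lambda$. The vertex $0$ is the only one with a loop, so
$\Phi(\Lambda e_0)\cong\Lambda e_0$. The ring $\End(\Lambda e_0)\cong R$ is commutative
by (L2). Hence $\Phi$ induces a well-defined automorphism $r(\Phi)$ of $R$. It depends
only on the isomorphism class of $\Phi$, and $r(\Phi\Phi')=r(\Phi)r(\Phi')$.
Using the isomorphism $\sigma_c:\Lambda e_0\to\Theta_c(\Lambda e_0)$ one finds
\begin{equation}\label{eq-r}
r(\Theta_c)(\epsilon)=\sigma_c^{-1}(\epsilon)=\epsilon-cs .
\end{equation}
In particular $\Theta_c$ is isomorphic to the identity only for $c=0$.

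\begin{proof}[Proof of Theorem~\ref{thm-exotic}]
(a) The category $\T_0$ has a model, and so it satisfies $(\mathrm O_{4n})$. Suppose
that $\T_c$ satisfies $(\mathrm O_{4n})$ too. By (L3) we can apply
Proposition~\ref{prop-unique} with $\ell=2n$, and we obtain $\Sigma_c\cong\Sigma_0$.
Then $c=0$ by \eqref{eq-r}. So for $c\ne0$ the category $\T_c$ violates
$(\mathrm O_{4n})$, and by Lemma~\ref{lem-model} it has no model.

For the other two parts we note that $\Sigma_0$ commutes up to isomorphism with every
autoequivalence $\Phi$. Indeed, $\Phi\Sigma_0\Phi^{-1}$ is again the suspension of a
triangulation with a model, and Proposition~\ref{prop-unique} applies.

(b) The undeformed algebra $L_n^0$ is periodic as a bimodule \cite{BES,Dugas}. As
$\Sigma_0^{-1}$ is given by the third syzygy of this bimodule, there is $d>0$ with
$\Sigma_0^d\cong\mathrm{id}$. Suppose that $\Sigma_c^k\cong\mathrm{id}$ for some $k>0$.
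Then
$$\mathrm{id}\cong\Sigma_c^{kd}\cong\Theta_{kdc}\,\Sigma_0^{kd}\cong\Theta_{kdc}.$$
Thus $kdc=0$, and $c=0$ in characteristic $0$.

(c) Here $a_0\ol a_0=\epsilon^2+\epsilon^3$. Let $\Phi:\T_c\to\T_{c'}$ be a $K$-linear
triangle equivalence. As an autoequivalence of $\proj\Lambda$ it comes from an
automorphism of $\Lambda$ fixing $e_0$. Hence $r(\Phi)$ preserves
$R\cap[\Lambda,\Lambda]$. Write $r(\Phi)(\epsilon)\in t\epsilon+\epsilon^2R$ with
$t\in K^\times$. In characteristic $2$ we have
$$r(\Phi)(\epsilon^2+\epsilon^3)\in t^2\epsilon^2+t^3\epsilon^3+\epsilon^4R .$$
By (L4) this element is a scalar multiple of $\epsilon^2+\epsilon^3$ modulo
$\epsilon^4R$. So $t=1$. Then $r(\Phi)$ fixes $s$, and by \eqref{eq-r} it commutes with
$r(\Theta_c)$. From $\Phi\Sigma_c\cong\Sigma_{c'}\Phi$ and
$\Phi\Sigma_0\cong\Sigma_0\Phi$ we obtain $\Phi\Theta_c\cong\Theta_{c'}\Phi$. Therefore
$r(\Theta_c)=r(\Theta_{c'})$, and $c=c'$.
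\end{proof}

\begin{Remark}
(1) The proof of Theorem~\ref{thm-exotic}(a) uses only the suspension. For $c\ne0$, no
triangulation on $\proj L_n^p$ with suspension $\Sigma_c$ has a model.
\smallskip

(2) By Theorem~\ref{thm-model}, a finite triangulated category over a perfect field
which is strongly triangulated in the sense of \cite{Maltsiniotis} is algebraic. For
$c\ne0$ the triangulation $\T_c$ cannot be refined to such a structure.
\smallskip

(3) We do not know the least $N$ for which $\T_c$ violates $(\mathrm O_N)$. Nor do we
know whether a finite triangulated category without a model can have the same
suspension as one with a model.
\end{Remark}

\begin{Example}
\begin{enumerate}
\item[(1)] {\bf The case $n=2$.} The algebra $L_2^0$ has dimension $10$, with relations
$\epsilon^2+a_0\ol a_0=0$, $\ol a_0a_0=0$ and $\epsilon^4=0$. Composing $\Sigma_0$ with
the twist by $\epsilon\mapsto\epsilon+\epsilon^3$ gives the triangulated category $\T_1$.
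It has two indecomposable objects, violates $(\mathrm O_8)$, and has no model. Over
$\mathbb F_2$ all its morphism sets are finite. Over $\mathbb Q$ or $\mathbb C$ its
suspension fixes both indecomposable objects and has infinite order.
\item[(2)] {\bf The case $n=2$ in characteristic $2$.} For the deformed algebra $L_2^1$
the first relation becomes $\epsilon^2+\epsilon^3+a_0\ol a_0=0$. If $K$ is infinite, the
categories $\T_c$ are infinitely many pairwise inequivalent triangulated categories with
the same underlying additive category. Exactly one of them has a model.
\end{enumerate}
\end{Example}

\end{document}
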